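\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbf R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The optimal class of obstacles]
{Global existence for wave and Klein--Gordon systems in an exterior domain:
the optimal class of obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35L70; Secondary 35L20, 35B44}

\begin{document}

\begin{abstract}
We determine the obstacles in $\R^3$ outside which all systems of wave and
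Klein--Gordon equations with the null condition, with any speeds and masses,
have global small solutions. They are exactly those whose cut-off resolvent
grows at most polynomially on the real axis. The massless components obey the
pointwise bounds that Katayama and Kubo proved for systems without masses under
exponential local energy decay. Outside every other obstacle, one fixed
semilinear system blows up for all positive multiples of some smooth, compactly
supported data.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a connected open set with smooth boundary. Its
complement $\mathcal O$, the obstacle, is a compact subset of $\{|x|<1\}$.
For an $\R^N$-valued function $u$ we consider the mixed problem
\begin{align}
&\square_iu_i:=(\pa_t^2-c_i^2\Delta+m_i^2)u_i=F_i(u,\pa u,\nabla\pa u)
 &&\text{in }(0,\infty)\times\Omega,\label{p1}\\
&u=0&&\text{on }(0,\infty)\times\pa\Omega,\label{p2}\\
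&u(0)=\phi,\quad \pa_tu(0)=\psi&&\text{in }\Omega,\label{p3}
\end{align}
where $1\le i\le N$, $c_i>0$, $m_i\ge0$, $\pa_0=\pa_t$ and $\pa=(\pa_t,\nabla)$.
The component $u_i$ is called \emph{massive} if $m_i>0$ and \emph{massless}
otherwise. The function $F$ is smooth and has no constant or linear part.
We impose the symmetry needed for the energy inequality: the coefficients
$\gamma_{ij}^{ls}=\pa F_i/\pa(\pa_l\pa_su_j)$ satisfy
\begin{equation}\label{sym}
\gamma_{ij}^{ls}=\gamma_{ji}^{ls},\qquad \gamma_{ij}^{ll'}=\gamma_{ij}^{l'l}
\qquad(1\le l,l'\le3,\ 0\le s\le 3).
\end{equation}

Suppose first that all masses vanish. The global existence theorem of
Klainerman \cite{Kl86} and Christodoulou \cite{Ch} under the null condition was
carried over to star-shaped obstacles by Keel, Smith and Sogge \cite{KSS}.
Metcalfe and Sogge \cite{MS}, and Metcalfe, Nakamura and Sogge \cite{MNS1,MNS2},
allowed several speeds and some trapped rays. Katayama and Kubo
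\cite[Theorem 1.2]{KK} gave a proof which uses only translations and rotations,
and obtained the estimates \eqref{d0} and \eqref{d1} below. Their obstacles are
\emph{admissible}: the local energy of linear waves decays exponentially, with
a finite loss of derivatives. The possibility of assuming only polynomial
decay is discussed in \cite{MNS1}.

With masses, much is known about the Cauchy problem. For one speed, quadratic
Klein--Gordon equations were treated by Klainerman \cite{Kl85} and Shatah
\cite{Sh}, and their coupling with wave equations by Georgiev \cite{Geo} and
Katayama \cite{Ka}. For several speeds and positive masses, the results of
Germain \cite{Ger} and of Ionescu and Pausader \cite{IP} were completed by Deng
\cite{De}.

Our purpose is to extend the theorem of Katayama and Kubo to arbitrary masses
and to the largest possible class of obstacles. The main difficulty is the
combination of masses with trapping. Near trapped rays the local energy
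estimates lose derivatives, so we must control the highest energy by
Gronwall's inequality. This requires decay like $1/t$ on average, and even a
logarithmic loss would destroy the polynomial bound on the energy.
We have two ingredients. One is a norm for Klein--Gordon sources, with a
logarithmic weight at low frequencies, which yields this averaged decay
whatever the resonances are (Section \ref{s:basic}). The other is a bound for
the massive components along light rays (Subsection \ref{ss:ray}), which shows
that they do not spoil the decay of the massless ones.

Several ideas are borrowed. The cut-off argument and the treatment of null
forms follow \cite{ST,KK}. Simultaneous localization in space and frequency is
used for Klein--Gordon systems in \cite{IP,De}, angular regularity in
\cite{De}, and radial space-time estimates in \cite{GS}. We also use the
hyperboloids of \cite{Kl85} and the normal forms of \cite{Sh}.

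Let $\cR(\lambda)=(-\Delta-\lambda^2)^{-1}$, $\im\lambda>0$, be the Dirichlet
resolvent, and put $\Omega_R=\Omega\cap\{|x|<R\}$. The operator
$\cR_R(\lambda)=1_{\Omega_R}\cR(\lambda)1_{\Omega_R}$ on $L^2$ continues
meromorphically to $\mathbf C$ and has no real poles \cite[Chapter 4]{DZ}.

\begin{definition}
{\rm(i)} The obstacle is {\bf weakly admissible} if for each $R>1$ there are
$C$ and $\ell$ such that
\begin{equation}\label{res}
\|\cR_R(\lambda)\|\le C(1+|\lambda|)^\ell\qquad(\lambda\in\R).
\end{equation}

\noindent{\rm(ii)} The data are {\bf compatible} if all the functions
$\pa_t^ju(0,\cdot)$, computed formally from \eqref{p1} and \eqref{p3}, vanish
on $\pa\Omega$.

\noindent{\rm(iii)} $F$ satisfies the {\bf null condition} if its quadratic part
$F^{(2)}$ contains no undifferentiated massless component and, whenever $m_i=0$,
$$
F_i^{(2)}\bigl(0,(X_s\mu_j),(X_lX_s\nu_j)\bigr)=0
$$
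for all $X\in\R^4$ with $X_0^2=c_i^2(X_1^2+X_2^2+X_3^2)$ and all
$\mu,\nu\in\R^N$ supported in $\{j: m_j=0,\ c_j=c_i\}$.
\end{definition}

Admissible obstacles are weakly admissible (see the end of Section
\ref{s:blow}). They include the non-trapping ones and those of Ikawa
\cite{Ik}. The bound \eqref{res} also holds for some obstacles which trap rays
between parallel flat faces \cite{CSGS}. The first requirement in (iii) is not
written in the definition in \cite{KK}, but it is used in the proof there, and
Ohta's example \cite{Oh} shows that it cannot simply be dropped.

\begin{theorem}\label{T1}
Let $\mathcal O$ be weakly admissible, let $c_i>0$ and $m_i\ge0$ be arbitrary,
and let $F$ satisfy \eqref{sym} and the null condition. For each $R_0>1$ there
are $K$, $\ve_0>0$ and $C$ with the following property. If
$\phi,\psi\in C^\infty(\overline\Omega;\R^N)$ are compatible, vanish for
$|x|\ge R_0$, and $\|\phi\|_{H^{K+1}}+\|\psi\|_{H^K}\le\ve\le\ve_0$, then
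\eqref{p1}--\eqref{p3} has a unique solution
$u\in C^\infty([0,\infty)\times\overline\Omega)$. Its massless components satisfy
\begin{align}
|u_i|&\le C\ve(1+t+|x|)^{-1}
 \log\Bigl(1+\frac{1+c_it+|x|}{1+|c_it-|x||}\Bigr),\label{d0}\\
|\pa u_i|&\le C\ve(1+|x|)^{-1}(1+|c_it-|x||)^{-1},\label{d1}
\end{align}
and its massive components satisfy
\begin{gather}
|u_i|+|\pa u_i|\le C\ve(1+|x|)^{-1}(1+t)^{-1/2}\log(2+t),\label{d2}\\
\int_t^\infty\|(u_i,\pa u_i)(s)\|_{L^\infty(\Omega)}^2\,ds
 \le C\ve^2(1+t)^{-1}.\label{d3}
\end{gather}
\end{theorem}

The assumption on the obstacle cannot be weakened, with or without mass.

\begin{theorem}\label{T2}
Suppose that $\mathcal O$ is not weakly admissible. Let
$\square=\pa_t^2-c^2\Delta+m^2$ with $c>0$ and $m\ge0$. There is
$\varphi\in C_0^\infty(\overline\Omega)$, vanishing to infinite order on
$\pa\Omega$, such that the Dirichlet problem for
\begin{equation}\label{bad}
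\square u_1=0,\qquad \square u_2=u_1^3,\qquad \square u_3=u_2^4+u_3^4
\end{equation}
with the compatible data $\phi=(\ve\varphi,0,0)$, $\psi=0$ has no global smooth
solution for any $\ve>0$.
\end{theorem}

Sections 2 and 3 contain notation and linear preliminaries. The basic
estimates are proved in Section \ref{s:basic}, Theorem \ref{T1} in Section
\ref{s:proof}, and Theorem \ref{T2} in Section \ref{s:blow}.

\section{Notation}

We write $r=|x|$, $\omega=x/r$ and $\jb y=(1+|y|^2)^{1/2}$. We fix a smooth
function $\zeta$ on $\R$, equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$. The symbol $\delta_1$ denotes a sufficiently small positive
constant. All functions are defined for $t\le T^*$, and no constant depends on
$T^*$.

Let $Z$ be the family of spatial fields $\pa_j$, $x_j\pa_l-x_l\pa_j$, and let
$\Gamma=(\pa_t,Z)$. These fields commute with radial Fourier multipliers. Put
$$
|f|_n=\sum_{|\alpha|\le n}|Z^\alpha f|,\qquad
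|f|'_n=\sum_{|\alpha|\le n}|\Gamma^\alpha f|,\qquad
\|f\|_n=\bigl\||f|_n\bigr\|_{L^2}.
$$
Let $[f](r)=\|f(r\,\cdot)\|_{L^2(S^2)}$ and
$\|f\|_{\cL^p}=\|[f]\|_{L^p(r^2dr)}$. By the Sobolev inequality on $S^2$, a
bound for $[f]$ gives one for $\sup_\omega|f|$ at the cost of two rotations.
We have
\begin{equation}\label{rad}
r^2[f]^2\le2\|f\|_{L^2}\|\nabla f\|_{L^2},\qquad
\|f\|^2_{\cL^4(r\ge R)}\le R^{-1}\|f\|_{L^2}\sup_r r[f].
\end{equation}

The parameters $T\ge1$, $Q\ge1$, $\rho\le1$ and $S\ge1/\rho$ are powers of $2$,
and so is $R$ when it is a summation index. We put
$$
I_T=[T,2T]\cap[0,T^*],\qquad \tau=\rho^2T.
$$
Time norms are taken over $I_T$ unless stated otherwise.

Let $1=\sum_\rho p_\rho(\xi)$ be a smooth radial dyadic partition, with
$p_\rho$ supported in $\rho/2\le|\xi|\le2\rho$ for $\rho<1$, and $p_1$ supported
in $|\xi|\ge1/2$. Let $\widetilde p_\rho$ be a similar cut-off, equal to $1$ on
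the support of $p_\rho$. The corresponding multipliers are $P_\rho$ and
$\widetilde P_\rho$. With $\sigma=21/40$ and $0<a<1$ we define
$$
\|h\|_{Y_\rho}=\|h\|_{L^\infty L^2}+\rho\|\jb{\rho x}^{-\sigma}h\|_{L^2L^2},
\qquad
\|f\|_{\rho,a}=\sup_{R\ge0}\jb{\rho R}^a\|f\|_{L^2(r\ge R)}.
$$
Since $\rho T^{1/2}\jb{\rho T}^{-\sigma}\le1$,
\begin{equation}\label{far}
\|h\|_{Y_\rho}\lesssim\|h\|_{L^\infty L^2}
\quad\text{if $h$ is supported in }r\gtrsim T.
\end{equation}
A Fourier multiplier whose symbol satisfies
\begin{equation}\label{mult}
|\mu(\xi)|+\rho|\nabla\mu(\xi)|\lesssim1
\end{equation}
is bounded on $L^2$ with weight $\jb{\rho x}^s$, $|s|\le1$, by Plancherel's
theorem, duality and interpolation. It is therefore bounded on $Y_\rho$ and,
by real interpolation, for the norm $\|\cdot\|_{\rho,a}$.

In linear statements $\square=\pa_t^2-c^2\Delta+m^2$, and $\square^{-1}G$ is the
forward solution in $\R^3$ for a real source $G$ vanishing for $t\le1$.
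When $m>0$ we put
$$
\Lambda=(m^2-c^2\Delta)^{1/2},\qquad
\cD_TG(t)=\int_T^te^{i(t-s)\Lambda}G(s)\,ds\quad(t\in I_T).
$$
Note that $\Lambda f$ is obtained from $(f,\nabla f)$ by multipliers satisfying
\eqref{mult}.

\section{Preliminaries}

The hypothesis \eqref{res} is used only through the next lemma, which is proved
in the appendix.

\begin{lemma}\label{L:loc}
Let $\mathcal O$ be weakly admissible, $m\ge0$ and $R>1$. Let $z,f_1,f_2$ be
smooth on $[0,T^*]\times\overline\Omega$ and vanish for $t\le1$. Suppose that
$\square z=f_1+f_2$, that $z=0$ on $\pa\Omega$, that $f_1=f_2=0$ for $r\ge R$,
and that $f_2=0$ for $r\le1$. Then, with $\ell'$ independent of $n$,
$$
\|z(t)\|_{H^n(\Omega_2)}\lesssim\mu(t)+\int_0^t\jb{t-s}^{-3/2}\mu(s)\,ds,
$$
where $\mu=\sum_{|\alpha|\le n+\ell'}\|\pa^\alpha f_1\|_{L^2}
+\|f_2\|_{H^{n+\ell'}}$.
\end{lemma}

We shall use the standard interpolation inequality
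\begin{equation}\label{int}
\bigl\||f|_k\bigr\|\lesssim\bigl\||f|_n\bigr\|^{1-\theta}
\bigl\||f|_{n'}\bigr\|^\theta,\qquad k=(1-\theta)n+\theta n'.
\end{equation}
For the supremum over $\Omega_2$, or over a shell $R\le r\le R+1$ with $R\ge1$,
it is the convexity of $C^n$ norms, on the shell in the variables $(r,\omega)$.
For $L^2(\R^3)$ and $Y_\rho$ it follows by integration by parts.

In the rest of this section $m>0$.

\begin{lemma}\label{L:prop}
There is $\delta_0\in(0,1/4)$ such that the kernels of $e^{it\Lambda}P_\rho$ and
$e^{it\Lambda}\widetilde P_\rho$ are
\begin{equation}\label{ker}
O\bigl(\rho^3(\rho r+\rho^2|t|)^{-5}\bigr)\quad
\text{if }r\le4\delta_0\rho|t|\text{ or }\rho|t|\le4\delta_0r.
\end{equation}
Moreover,
\begin{equation}\label{Y}
\|e^{it\Lambda}\widetilde P_\rho f\|_{Y_\rho}\lesssim\|f\|_{L^2},\qquad
\|P_\rho\cD_TG\|_{Y_\rho}\lesssim\|P_\rho G\|_{L^1L^2}.
\end{equation}
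\end{lemma}

\begin{proof}
On the support of $\widetilde p_\rho$ we have $|\nabla\Lambda|\sim\rho$ and
$|\pa_\xi^\beta\Lambda|\lesssim\rho|\xi|^{1-|\beta|}$ for $\beta\ne0$. Five
integrations by parts give \eqref{ker}. The Fourier transform of a density
$g$ on a sphere has norm $O(R^{1/2}\|g\|_{L^2})$ in $L^2(r\le R)$, uniformly
in the radius of the sphere \cite{AH}. Polar coordinates in $\xi$ and
Plancherel's theorem in $t$ thus give
$\|e^{it\Lambda}\widetilde P_\rho f\|_{L^2L^2(r\le R)}
\lesssim(R/\rho)^{1/2}\|f\|_{L^2}$.
Summation over $R\ge1/\rho$ proves the first bound in \eqref{Y}. The second
follows from Minkowski's inequality.
\end{proof}

\begin{lemma}\label{L:shell}
Let $R\ge1$, let $J$ be an interval of length $O(R)$, and let
$A=\{R/2\le r\le4R\}$. Then
\begin{multline*}
\bigl\|r[v]+r[\pa_tv]\bigr\|_{L^6(J\times[R,2R],\,dt\,dr)}\\
\lesssim\bigl\||v|_3+|\pa_tv|_3\bigr\|_{L^\infty(J;L^2(A))}
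+\bigl\||\square v|_1\bigr\|_{L^1(J;L^2(A))}.
\end{multline*}
\end{lemma}

\begin{proof}
Take $\chi\in C_0^\infty(1/2,4)$ equal to $1$ near $[1,2]$, and put
$W=\chi(r/R)rv$. Then
\begin{equation}\label{oneD}
(\pa_t^2-c^2\pa_r^2+m^2)W=\chi r\square v+e,
\end{equation}
where $e$ is the sum of $c^2r^{-2}\Delta_\omega W$ and a commutator. Its norm in
$L^2_\omega H^1_r$ is $O(R^{-1}\||v|_3\|_{L^2(A)})$. For each $\omega$ apply the
one-dimensional estimate
$\|e^{it\Lambda}f\|_{L^6(\R^2)}\lesssim\|f\|_{H^1(\R)}$ of \cite{St77} and
Duhamel's formula. Then use Minkowski's inequality.
\end{proof}

\begin{lemma}\label{L:free}
Let $\square v=0$ in $\R^{1+3}$, with data $(v_0,v_1)$ at $t=0$.

\noindent{\rm(i)} If $c|\nabla\varphi|\le1$, then
$\|v(\varphi(x),x)\|_{L^2_x}\lesssim\|(v_0,v_1)\|_{H^1\times L^2}$.

\noindent{\rm(ii)} If the data vanish for $r\ge S\ge1$, then
$r[v]\lesssim(S/t)^{1/2}\|(v_0,v_1)\|_{H^2\times H^1}$ for $t>0$.

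\noindent{\rm(iii)} Suppose in addition that $\|v_0\|_5+\|v_1\|_4\le1$ and
$S\le\delta_1T$. Fix $c'>0$, and let $L,R\ge1$ and $|q|,R\gtrsim T/L$. On the
segment of the line $r=\pm(c't-q)$ where $t\in I_T$ and $R\le r\le2R$, we have
$$
\int r^2[v]^2\,dt\lesssim L^4(1+S^2/T).
$$
\end{lemma}

\begin{proof}
We may take $c=1$. The energy flux density through the graph of $\varphi$ is at
least $m^2|v|^2/2$, which gives (i).

(ii) Put $t'=t+2S$. The components of $\widetilde v=(t'\nabla+x\pa_t)v$ are
solutions, with energy norm $O(S\|(v_0,v_1)\|_{H^2\times H^1})$. A point of the
support of $v$ with $t>0$ lies on a hyperboloid $t'^2-r^2=\text{const}>0$,
along which $dv/dr=\omega\cdot\widetilde v/t'$. Integrating outwards along it
gives $r^2[v]^2\le2t^{-1}\int|v||\widetilde v|\,dx$. Now apply (i).

(iii) Write the line as $r=r_0+\beta t$. If $|\beta|\ge1$, use (i). Let
$|\beta|<1$, and restrict the segment to $r\le t+S$, so that $t-\beta r\sim T$.
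Put
$$
X=\pa_t+\beta\pa_r,\qquad Y=\beta\pa_t+\pa_r,\qquad M=(1-\beta^2)m^2.
$$
We regard $W$ in \eqref{oneD} as $L^2(S^2)$-valued. It satisfies
$(X^2-Y^2+M)W=(1-\beta^2)e$, with $e=O(R^{-2})$ on the segment, and
$$
2\re\overline{YW}(X^2-Y^2+M)W
=2X\re(\overline{YW}XW)-Y(|XW|^2+|YW|^2-M|W|^2).
$$
Integrate over the region $r\ge r_0+\beta t$, for the times of the segment.
This gives, with integrals along the segment,
\begin{equation}\label{flux}
\int(|XW|^2+|YW|^2-M|W|^2)\,dt=O(1).
\end{equation}
Next multiply the equation by $\overline W$, integrate by parts along the
segment, and add \eqref{flux}. The endpoint terms are bounded by \eqref{rad}, so
\begin{equation}\label{flux2}
\int(|YW|^2-\re\overline W\,Y^2W)\,dt=O(1).
\end{equation}

On the segment $(1-\beta^2)(t\pa_r+r\pa_t)=(t-\beta r)Y+r_0X$. Put
$\vartheta=r_0/(t-\beta r)$. Then $L^{-1}\lesssim|\vartheta|\lesssim1$ and
$X\vartheta=O(1/T)$. Apply (ii) to $v$, to $\pa v$ and to their images under
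$t\nabla+x\pa_t$. We find that $W$ and $\pa W$ are $O((S/T)^{1/2})$, and that
$$
|(Y+\vartheta X)W|+|(Y+\vartheta X)YW|\lesssim L(S/T)^{3/2}.
$$
Hence, modulo $O(1+LS^2/T)$,
$$
-\int\overline W\,Y^2W\equiv\int\vartheta\overline W\,XYW
\equiv-\int\vartheta\,\overline{XW}\,YW\equiv\int|YW|^2.
$$
By \eqref{flux2}, $\int|YW|^2\lesssim1+LS^2/T$. It follows that
$\int|XW|^2\lesssim L^4(1+S^2/T)$, and \eqref{flux} completes the proof.
\end{proof}

\section{Basic estimates}\label{s:basic}

All estimates in this section are in $\R^3$. We begin with the wave equation.
Fix $c,C_0>0$ and let $\Sigma=\{t\ge1,\ 1\le r\le C_0t\}$. For $H(t,r)\ge0$ put
$$
\cJ_{T,Q}(H)=\sum_{1\le R\le2C_0T}\ \sup_{\pm,\ Q\le\jb q\le2Q}\int rH\,dt.
$$
Here the integral is over the part of the line $r=\pm(ct-q)$ in $\Sigma$ on
which $t\in I_T$ and $R\le r\le2R$. This part is empty unless $Q\lesssim T$,
and for incoming lines it is empty unless $Q\sim T$.

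\begin{lemma}\label{L:wave}
Let $m=0$ and $3/4\le p\le1$. Let $G$ be supported in $\Sigma$, and put
$v=\square^{-1}G$, $q=ct-r$, $\Phi=r^{-1}\int_{|q|}^{ct+r}\jb y^{-p}dy$.
Suppose that $\cJ_{T,Q}(H)\le Q^{1/4-p}T^{-1/4}$ for all $T,Q$.
If $|G|\le H$, then $|v|\lesssim\Phi$. If $|G|_4\le H$, then in $\Sigma$
$$
|(\pa_t+c\pa_r)v|\lesssim r^{-1}\Phi,\qquad|\pa v|\lesssim r^{-1}\jb q^{-p}.
$$
\end{lemma}

\begin{proof}
Take $c=1$. Summing in $T$, we see that the integral of $rH$ over a whole line
$r=\pm(t-y)$ is $O(\jb y^{-p})$. Let $v_l,G_l$ be the projections on the
spherical harmonics of degree $l$, and let $\Pi_l$ be the Legendre polynomial.
The formulas of Kirchhoff and Funk--Hecke give
$$
rv_l(t,r\omega)=\frac12\iint_D\Pi_l(z)\,\lambda G_l(s,\lambda\omega)\,d\lambda\,ds,
\qquad z=\frac{r^2+\lambda^2-(t-s)^2}{2r\lambda},
$$
where $D=\{|r-\lambda|\le t-s\le r+\lambda,\ s\ge0\}$. On $D$ we have
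$|q|\le s+\lambda\le t+r$, so that $r^{-1}\iint_D\lambda H\lesssim\Phi$.
The case $l=0$ and the positivity of the fundamental solution prove the first
claim.

If $|G|_4\le H$, then $\sum_l(1+l)^2|G_l|\lesssim H$. Also $|\Pi_l|\le1$ and
$|\Pi_l'|\le l^2$ on $[-1,1]$. On $D$,
$$
|(\pa_t+\pa_r)z|\le2/r,\qquad|\pa_tz|+|\pa_rz|\lesssim1/\min(r,\lambda).
$$
The field $\pa_t+\pa_r$ moves only the side $s+\lambda=t+r$ of $D$, which gives
the second claim. The other sides lie on the lines $s\pm\lambda=q$ and contribute
$O(\jb q^{-p})$ to $\pa_{t,r}(rv)$. Since $\Phi\lesssim\jb q^{-p}$, it remains
to bound $\iint_{D\cap\{\lambda\le r\}}H$. On the part where $\lambda\sim R$,
the sum $s+\lambda$ ranges over an interval of length $O(R)$. Foliating by
incoming lines and summing in $R$, we get
$\sum_{T\gtrsim\jb q}T^{-p}\lesssim\jb q^{-p}$. The angular derivatives are
covered by the first claim.
\end{proof}

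From now on in this section $m>0$ and $2/5\le a\le1/2$. For a function $d$ on
$I_T\times\R^3$ let
$$
\|d\|_{\rho,T,S}=\begin{cases}
\|d\|_{Y_\rho}&\text{if }S\le\rho^{-1}+\rho T,\\
\|d\|_{L^\infty L^2(r\ge S)}&\text{otherwise.}\end{cases}
$$
With $\varpi(\rho)=(1+|\log\rho|)^{-3}$, our norm for sources is
$$
\|G\|_{X^a_n}=\sum_{|\alpha|\le n}\ \sup_{\rho,S}\
\frac{(\rho S)^a}{\rho^{1/2}\varpi(\rho)}
\sum_T\|P_\rho\cD_TZ^\alpha G\|_{\rho,T,S}.
$$
A \emph{$(\rho,a)$-block} on $I_T$ is a function $h=e^{it\Lambda}f+d$, where
$f(x)$ and $d(t,x)$ have frequencies in the support of $p_\rho$ and
$$
\|(\nabla/\rho)^\beta f\|_{\rho,a}
+\jb\tau^a\|(\nabla/\rho)^\beta d\|_{Y_\rho}\le\rho^{1/2}\qquad(|\beta|\le2).
$$

\begin{lemma}\label{L:dec}
Let $\|G\|_{X^a_{n+3}}\le1$, $v=\square^{-1}G$ and $|\alpha|\le n$. On each
$I_T$, every component of $P_\rho Z^\alpha(v,\pa v,\nabla\pa v)$ is
$C\varpi(\rho)$ times the real part of a $(\rho,a)$-block, and this
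decomposition commutes with $Z$. For $\rho<1$ it suffices that
$\|G\|_{X^a_n}\le1$.
\end{lemma}

\begin{proof}
Put $d_T=P_\rho\cD_TG$ and $A=\rho^{1/2}\varpi(\rho)$. On $I_T$,
$$
P_\rho(\pa_t+i\Lambda)v=e^{it\Lambda}f+d_T,\qquad
f=\sum_{T'<T}e^{-2iT'\Lambda}d_{T'}(2T').
$$
The choices $S=1/\rho$ and $S\sim\rho^{-1}+\rho T$ give
$\sum_{T'}\|d_{T'}\|_{Y_\rho}\le A$ and
$\|d_T\|_{Y_\rho}\lesssim A\jb\tau^{-a}$. If $\rho T'<S$ and $C$ is large, then by
\eqref{ker} the operator
$1_{r\ge CS}\,e^{-2iT'\Lambda}\widetilde P_\rho1_{r\le S}$ has norm
$O((\rho S)^{-2})$ on $L^2$. Hence
$$
\|f\|_{L^2(r\ge CS)}\lesssim\sum_{T'}\|d_{T'}\|_{\rho,T',S}+(\rho S)^{-2}A
\lesssim(\rho S)^{-a}A.
$$
The same holds for $Z^\beta G$. Each component of $Z^\alpha(v,\pa v,\nabla\pa v)$
is the real part of
$\sum_{|\beta|\le|\alpha|}\mu_\beta(D)(\pa_t+i\Lambda)Z^\beta v$, with smooth
symbols of order at most $1$. If $\rho<1$, the symbols
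$\mu_\beta(\xi)(\xi/\rho)^{\beta'}\widetilde p_\rho$ with $|\beta'|\le2$ satisfy
\eqref{mult}. If $\rho=1$, they cost at most three derivatives.
\end{proof}

\begin{lemma}\label{L:block}
Let $h=e^{it\Lambda}f+d$ be a $(\rho,a)$-block and
$\cI=\{r\le\delta_0\rho T\}$. Then
\begin{align}
&\|1_\cI(\nabla/\rho)^\beta h\|_{Y_\rho}\lesssim\rho^{1/2}\jb\tau^{-a}
 \qquad(|\beta|\le2),\label{b0}\\
&r[h]\lesssim T^{-a}\quad\text{(with a factor $\log(2+T)$ if $a=1/2$)},\label{b1}\\
&\|h\|_{L^2\cL^\infty}\lesssim T^{-a},\label{b2}\\
&\|h\|_{L^2\cL^4(r\ge R)}\lesssim R^{-1/2}(\rho T)^{1/4},\label{b3}\\
&\|h\|_{L^2\cL^4(\cI)}+\|d\|_{L^2\cL^4}\lesssim\rho^{-1/2}T^{-3/8},\label{b4}\\
&\|h\|_{L^2\cL^4}\lesssim\min\{(\rho T)^{-1/4},T^{-1/8}\}.\label{b5}
\end{align}
If $h_j$ is a $(\rho_j,a)$-block for $j=1,2$, possibly for different masses and
speeds, and $\rho_1\le\rho_2$, then for $R\ge0$
\begin{equation}\label{bil}
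\bigl\|[h_1][h_2]\bigr\|_{L^1L^2(r\ge R)}\lesssim\frac{(\rho_2T)^{1/2}}{R+\rho_2T}.
\end{equation}
\end{lemma}

\begin{proof}
If $\tau\le1$, then \eqref{b0}--\eqref{b5} follow from \eqref{Y}, \eqref{rad},
and the Sobolev bounds $\|h\|_{L^4}\lesssim\rho^{5/4}$,
$\|h\|_{L^\infty}\lesssim\rho^2$. Let $\tau\ge1$. To get \eqref{b0}, split
$\nabla^\beta f$ into its parts inside and outside $\cI$, and apply \eqref{ker}
to the first and \eqref{Y} to the second.

Split the data $(f,i\Lambda f)$ by a smooth radial dyadic partition in $x$. Then
$e^{it\Lambda}f=\sum_{S\ge1/\rho}v_S$, where the data of $v_S$ vanish for
$r\ge S$. Their norm in $H^2\times H^1$, as well as
$\|v_S\|_{L^2}+\rho^{-1}\|\nabla v_S\|_{L^2}$, is $O(\rho^{1/2}(\rho S)^{-a})$.
By Lemma \ref{L:free}(ii) and \eqref{rad},
\begin{equation}\label{vS}
r[v_S]\lesssim\min\{S/T,\rho\}^{1/2}\rho^{1/2}(\rho S)^{-a},\qquad
r[d]\lesssim\rho\tau^{-a}.
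\end{equation}
Summation gives \eqref{b1}. Since $a>1/4$, the second inequality in \eqref{rad}
then gives \eqref{b3}, and also
$\|d\|_{L^2\cL^4(\cI^c)}\lesssim\rho^{1/4}\tau^{-a}$. Outside $\cI$ we have
$[h]\lesssim\rho/r\lesssim1/T$, which suffices for \eqref{b2}.

Apply the Sobolev inequality on a central ball, and in the variable $r$ on
shells of width about $1/\rho$. This gives
\begin{align*}
\|h\|_{\cL^4(\cI)}&\lesssim\rho^{3/4}\sum_{|\beta|\le2}
 \|\jb{\rho x}^{-1/2}(\nabla/\rho)^\beta h\|_{L^2(\cI)},\\
\|h\|_{\cL^\infty(\cI)}&\lesssim\rho^{3/2}\sum_{|\beta|\le2}
 \|\jb{\rho x}^{-1}(\nabla/\rho)^\beta h\|_{L^2(\cI)}.
\end{align*}
By \eqref{b0}, the $L^2(I_T)$ norms of these quantities are
$O(\rho^{1/4}\tau^{1/40-a})$ and $O(\rho\tau^{-a})$. The same holds for $d$.
As $a-1/40\ge3/8$, we obtain \eqref{b2} and \eqref{b4}. Together with \eqref{b3}
we get $\|h\|_{L^2\cL^4}\lesssim\rho^{1/4}\tau^{-1/4}$, hence \eqref{b5}.

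For \eqref{bil}, use \eqref{b3} twice where $r\ge\max(R,\delta_0\rho_2T)$. Where
$r\le\delta_0\rho_2T$, use \eqref{b4} for $h_2$ and the bound $T^{-1/8}$ for $h_1$.
\end{proof}

\begin{lemma}\label{L:src}
Let $G$ be a real function on $I_T\times\R^3$.

\noindent{\rm(i)} If $G=0$ for $r\ge S/2$ and $\rho T\le\delta_0S$, then
$$\|P_\rho\cD_TG\|_{\rho,T,S}\lesssim\rho^{-1/2}S^{-2}\|G\|_{L^1L^1}.$$

\noindent{\rm(ii)} If $G$ is supported in a fixed ball, then
$\|P_\rho\cD_TG\|_{Y_\rho}\lesssim\rho^{1/2}\|G\|_{L^2H^1}$.

\noindent{\rm(iii)} If $G$ is supported where $r\ge1$ and $r\sim T$, then
$\|P_\rho\cD_TG\|_{Y_\rho}\lesssim A$, where $A$ is either of
$$
\bigl\|r\sup\nolimits_\omega|G|_4\bigr\|_{L^{6/5}(dt\,dr)},\qquad
\bigl\|\jb{c't-r}^{3/4}|G|_4\bigr\|_{L^2L^2}\quad(c'>c\text{ fixed}).
$$
\end{lemma}

\begin{proof}
(i) If $S>\rho^{-1}+\rho T$, use \eqref{ker}. Otherwise $S=1/\rho$ and $\rho<1$,
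and we use \eqref{Y} and Bernstein's inequality.

(ii) We have $\|\jb{\rho x}^\sigma P_\rho G\|_{L^2}\lesssim\rho^{3/2}\|G\|_{L^2}$,
so the $L^\infty L^2$ bound follows from the dual of \eqref{Y}. For the other
part, extend $G$ by zero and use Plancherel's theorem in $t$. We must estimate
$(z-\Lambda)^{-1}P_\rho\widehat G(z)$ uniformly for $\im z<0$. If $\re z\le0$, then
$(z-\Lambda)^{-1}$ is bounded on $L^2$. If $\re z\ge0$, it differs from
$2\Lambda(z^2-\Lambda^2)^{-1}$ by the bounded operator $(z+\Lambda)^{-1}$. The
kernel of $(z^2-\Lambda^2)^{-1}$ is $O(|x-y|^{-1})$. Hence
$(z^2-\Lambda^2)^{-1}\widehat G$ and its gradient are
$O(\jb x^{-1}\|\widehat G\|_{H^1})$. Finally,
$\rho\|\jb{\rho x}^{-\sigma}\jb x^{-1}\|_{L^2}\lesssim\rho^{1/2}$.

(iii) The operator $B=(1-\Delta-\Delta_\omega)^2$ is a polynomial of degree $4$
in $Z$. It commutes with $\Lambda$, and $\|B^{-1}f\|_4\lesssim\|f\|_{L^2}$. Pair
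$BG$ with $e^{is\Lambda}B^{-1}f$. Estimate the latter by Lemma \ref{L:shell},
or by Lemma \ref{L:free}(i) on the cones $c't-r=\text{const}$. We obtain
$\|\int_Je^{-is\Lambda}G\,ds\|_{L^2}\lesssim A$ for every interval $J\subset I_T$.

Divide $I_T$ into $O(1)$ intervals $J$ of length at most $\delta_1T$. Then
$\cD_T(1_JG)=(\pa_t+i\Lambda)v$, where $v=\square^{-1}(1_JG)$ is real and so has
energy norm $O(A)$. During $J$, $v$ is supported in $r\gtrsim T$ and \eqref{far}
applies. After $J$ it is a free wave and \eqref{Y} applies.
\end{proof}

We now treat products of two massive components. It is essential that
\eqref{low} below loses no derivative.

\begin{theorem}\label{T:KK}
Let $a=0.49$ and $k\ge10$. For each $j$ with $m_j>0$ let $\|G_j\|_{X^a_k}\le1$ and
$v_j=\square_j^{-1}G_j$. Put $V=(v_j,\pa v_j,\nabla\pa v_j)_j$, and let $\cB$ be a
quadratic form. There are positive $\nu$, $\rho_*$ and $\eta\le1/20$, depending
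only on the masses and speeds, with the following property. Put
$\cB_\rho=\cB(\sum_{\rho'\le\rho^\nu}P_{\rho'}V)$ for $\rho\le\rho_*$, and
$\cB_\rho=0$ otherwise. Then
\begin{equation}\label{low}
\sum_T\|P_\rho\cD_TZ^\alpha\cB_\rho\|_{\rho,T,S}\lesssim\varpi(\rho)S^{-1/2}
\qquad(|\alpha|\le k),
\end{equation}
and, for $T\gtrsim\rho^{-1/2}$,
\begin{equation}\label{high}
\|P_\rho\cD_TZ^\alpha(\cB(V)-\cB_\rho)\|_{Y_\rho}\lesssim\rho^\eta T^{-1/2}
\qquad(|\alpha|\le k-10).
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{L:dec} we must consider products $\varpi(\rho_1)\varpi(\rho_2)h_1h_2$
of blocks or their conjugates, with $\rho_1\le\rho_2$. The factor carrying fewer
fields can take two more rotations, so \eqref{bil} holds for $h_1h_2$. Only
$\rho_2\ge\rho/8$ contributes.

For \eqref{low} put $L=\rho_2T$. If $L\ge\delta_0S/8$, then \eqref{Y} and
\eqref{bil} give $\|P_\rho\cD_T(h_1h_2)\|_{\rho,T,S}\lesssim L^{-1/2}$. If
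$L<\delta_0S/8$, the part of the source in $r\ge S/2$ contributes $O(L^{1/2}/S)$.
By \eqref{bil} on dyadic shells, the rest has norm $O((SL)^{1/2})$ in $L^1L^1$, so
it also contributes $O(L^{1/2}/S)$, by Lemma \ref{L:src}(i). The sum over $T$ is
$O(S^{-1/2})$. Since
$$
\Bigl(\sum_{\rho'\le\rho^\nu}\varpi(\rho')\Bigr)^2
\lesssim(1+|\log\rho|)^{-4}\le\varpi(\rho),
$$
we obtain \eqref{low}.

For $\rho>\rho_*$, \eqref{high} follows from \eqref{bil}. Let $\rho\le\rho_*$ and
$\kappa=\rho^\nu$. The remaining products have $\rho_1\sim\rho_2>\kappa$. Write
$h_j=e^{\pm it\Lambda_j}f_j+d_j$, where $\Lambda_1,\Lambda_2$ belong to the two
factors. By \eqref{b4} and \eqref{b5}, the terms containing some $d_j$ are
$O(\kappa^{-1}T^{-5/8})$ in $L^1L^2$.

Consider the real analytic function
$\Phi(s)=\pm\Lambda_1(s)\pm\Lambda_2(s)-m$ of $s=|\xi|$. As $s\to\infty$ it tends
to $\pm\infty$ or to $-m\ne0$. So it has finitely many zeros, all of finite
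order. Let $\beta(s)$ be a smooth cut-off with total variation $O(1)$. We take
it equal to $1$ within distance $\kappa$ of the positive zeros and for
$s\ge2/\kappa$, and supported within distance $2\kappa$ of them or in
$s\ge1/\kappa$. Then $\beta(|D|)f_2=0$ unless $\rho_2\sim1$.

Characteristic functions of balls are uniformly bounded multipliers on
$H^{9/20}(\R^3)$ \cite{St67}, and hence so is $\beta(|\xi|)$. Together with the
embedding $H^{9/20}\subset L^{20/7}$, this gives
\begin{align*}
\|\jb x^{9/20}\beta(|D|)f\|_{L^2}&\lesssim\|\jb x^{9/20}f\|_{L^2},\\
\|\beta(|D|)f\|_{L^2}&\lesssim\kappa^{3/20}\|\jb x^{9/20}f\|_{L^2}
+\kappa\|\nabla f\|_{L^2}.
\end{align*}
By H\"older's inequality, the free wave with profile $\beta(|D|)f_2$ is
$O(\kappa^{1/60})$ times a $(\rho_2,2/5)$-block or its conjugate. By \eqref{bil}
it contributes $O(\kappa^{1/60}T^{-1/2})$.

On the support of $(1-\beta)\widetilde p_{\rho_2}$ we have
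$|\Phi|\gtrsim\kappa^{M_0}$ for some $M_0$. The phase
$$
\Theta=\pm\Lambda_1(\xi_1)\pm\Lambda_2(\xi_2)-\Lambda(\xi_1+\xi_2)
=\Phi(|\xi_2|)+O(|\xi_1+\xi_2|)
$$
has the same lower bound there if $|\xi_1+\xi_2|\le2\kappa^{M_0+1}$. Thus the
symbol
$$
(i\Theta)^{-1}\bigl((1-\beta)\widetilde p_{\rho_2}\bigr)(\xi_2)\,
\bigl(1-\zeta(\kappa^{-M_0-1}|\xi_1+\xi_2|)\bigr)
$$
has a kernel of norm $O(\kappa^{-M_1})$ in $L^1(\R^6)$, where $M_1$ depends only
on $M_0$. Let $\mathcal M(t)$ be this bilinear multiplier applied to the two free
waves $e^{\pm it\Lambda_j}f_j$. If $2\rho\le\kappa^{M_0+1}$, the remaining Duhamel
integral equals $P_\rho(\mathcal M(t)-e^{i(t-T)\Lambda}\mathcal M(T))$.

By \eqref{b1}, \eqref{b5} and the Sobolev inequality, each free wave is
$O(\jb r^{-1}T^{-a})$ pointwise and $O((\kappa T)^{-1/4})$ in $L^2L^4$. Hence
$\mathcal M=O(\kappa^{-M_1-1}T^{-1/4-a})$ in $L^\infty L^2\cap L^2L^2$. Altogether
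we have the bound $(\kappa^{1/60}+\kappa^{-M_1-1}T^{-1/8})T^{-1/2}$. As
$T^{-1/8}\lesssim\rho^{1/16}$, this proves \eqref{high} with $\eta=\nu/60$, if
first $\nu$ and then $\rho_*$ are chosen small.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{s:proof}

Let $\eta$ be as in Theorem \ref{T:KK} for all the massive equations, and let
$\eta=1/20$ if there are none. Put
$$
a=0.49,\qquad b=1-\eta/8>0.99,\qquad E=\ve^{2/3},\qquad K=3k/2,
$$
where $k$ is a large multiple of $4$. We write $k^-$ for an integer $k-s$, where
$s$ does not depend on $k$ and may increase from line to line. Constants may
depend on $k$, and $\ve$ is chosen last. Note that $E^2\le\ve$.

As in \cite{KK}, we use the standard local theory \cite{ST,Kato}, in which the
mass terms are of lower order. It gives a unique smooth solution on $[0,3]$ with
$\sum_{|\alpha|\le K+1}\|\pa^\alpha u\|_{L^2}\lesssim\ve$. The solution continues as
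long as this norm stays finite and the derivatives of order at most $2$ stay
small. It vanishes for $r\ge C_0t$, $t\ge1$, for a suitable $C_0$.

We abbreviate $F(u,\pa u,\nabla\pa u)$ to $F(u)$, and put
$$
w=\zeta(t)\zeta(r)u,\qquad G_i=\square_iw_i=F_i(w)+g_i,\qquad
w_i^0=\square_i^{-1}F_i(w).
$$
Then $w$ is supported in $\Sigma$, and $g_i$ in a fixed ball. For $t\ge2$,
\begin{equation}\label{g}
g_i=-c_i^2[\Delta,\zeta(r)]u_i+\zeta(r)F_i(u)-F_i(w),
\end{equation}
which vanishes for $r\ge2$. The function $z_i=\zeta(t)u_i-\zeta(r/2)w_i^0$ equals
$u_i$ for $t\ge2$, $r\le2$. It satisfies the hypotheses of Lemma \ref{L:loc} with
\begin{equation}\label{f}
f_2=c_i^2[\Delta,\zeta(r/2)]w_i^0,\qquad
f_1=(1-\zeta(r/2))F_i(u)\quad(t\ge2).
\end{equation}
For $t\le2$, both $g_i$ and $f_1$ are $O(\ve)$.

Let $w'$ be the vector of massless components of $w$, and let
$V=(w_j,\pa w_j,\nabla\pa w_j)_{m_j>0}$. Put
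$$
q_i=c_it-r,\qquad D_i=\pa_t+c_i\pa_r,\qquad \Psi_i=t^{-1}\log(2+t/\jb{q_i}).
$$
We make the following assumptions for $1\le t\le T^*$, where $T^*\ge3$. For
massive $i$, with $y_i=\sup_{\Omega_2}(|u_i|_k+|\pa u_i|_k)$,
\begin{equation}\label{A1}
\|G_i\|_{X^a_k}\le E,\qquad y_i(t)\le Et^{-a},\qquad\|y_i\|_{L^2(I_T)}\le ET^{-a}.
\end{equation}
For massless $i$,
\begin{equation}\label{A2}
\begin{gathered}
|u_i|_k+r|D_iw_i|_k\le Et^{-b},\qquad|\pa u_i|_k\le E\jb r^{-1}\jb{q_i}^{-b},\\
|u_i|_{k/2}\le E\Psi_i.
\end{gathered}
\end{equation}
The best constants in these bounds are $O(\ve)$ for $T^*=3$ and depend
continuously on $T^*$. For the $X^a_k$ norm this holds because, by Lemma
\ref{L:src}(i), the terms of the supremum tend to zero as $S\to\infty$, uniformly
in $\rho\ge1/S$ and for bounded $T^*$. We shall prove \eqref{A1} and \eqref{A2}
with $C\ve$ in place of $E$.

Lemmas \ref{L:dec} and \ref{L:block} and the assumptions give
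\begin{gather}
|V|_{k^-}\lesssim Er^{-1}t^{-a},\qquad\|V\|_{k^-}+\|\pa w\|_{k^-}\lesssim E,\label{C1}\\
\bigl\|\sup\nolimits_\Omega(|u|_{k^-}+|\pa u|_{k^-})\bigr\|_{(L^2\cap L^\infty)(I_T)}
\lesssim ET^{-a}.\label{C2}
\end{gather}
Let $U=(\pa u,(m_ju_j)_j)$. By \eqref{p1} and induction, $\pa_t^jU$ is a smooth
function of $u,U,\dots,\nabla^jU$, which is $O(|u|^3)$ when the arguments other
than $u$ vanish. Hence
\begin{equation}\label{time}
|U|'_n\lesssim|U|_n+|u|_n^3\qquad(n\le k^-).
\end{equation}

\subsection{Estimates of the massive components}\label{ss:KG}
Let $m_i>0$, and let $\cB(V)$ be the part of $F_i^{(2)}(w)$ with two massive
factors. We call a source $G$ \emph{regular} if
\begin{equation}\label{reg}
\|P_\rho\cD_TZ^\alpha G\|_{Y_\rho}\lesssim\ve\rho^\eta T^{-1/2}
\qquad(T\gtrsim\rho^{-1/2},\ |\alpha|\le k^-).
\end{equation}
A bound $\ve T^{-3/5}$ is enough for this. We claim that $F_i(w)-\cB_\rho$ is
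regular. Theorem \ref{T:KK} covers $\cB(V)-\cB_\rho$. For the other terms we use
\eqref{Y} and the identity
\begin{equation}\label{ibp}
i\Lambda\cD_TH=\cD_T\pa_tH-H(t)+e^{i(t-T)\Lambda}H(T).
\end{equation}

\emph{Higher order terms.} Let $H_0(w')$ be $F_i$ with all arguments except $w'$
set to zero, and let $H_1=F_i(w)-F_i^{(2)}(w)-H_0$. Both $H_1$ and $\pa_tH_0$ are at
least cubic and have a factor $V$, $\pa w$ or $\nabla\pa w$. By \eqref{C1} and
\eqref{C2}, their $Z$-derivatives are $O(E^3T^{-2a})$ in $L^1L^2$. Since
$\|H_0\|_{k^-}\lesssim E^3T^{3/2-3b}$, \eqref{ibp} shows that $H_0$ is regular too.

\emph{Products of $V$ and a derivative of a massless $w_j$.} Split the product
with the cut-off $\zeta(4r/(c_jt))$. The inner part is $O(ET^{-b}|V|_{k^-}/r)$.
Use \eqref{C2} for $r\le T^{1/2}$ and \eqref{C1} for $r\ge T^{1/2}$. Its norm in
$L^1L^2$ is then $O(E^2T^{3/4-a-b})$. The outer part is
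$O(E^2T^{-2-a}\jb{q_j}^{-b})$, and the first bound in Lemma \ref{L:src}(iii) gives
$O(E^2T^{-1/6-a})$.

\emph{Products of derivatives of massless $w_j$ and $w_l$.} If $c_j\ne c_l$, then
\begin{equation}\label{cross}
\jb{q_j}^{-b}\jb{q_l}^{-b}\lesssim t^{-b}(\jb{q_j}^{-b}+\jb{q_l}^{-b}),
\end{equation}
so the product is $O(E^2T^{1-2b})$ in $L^1L^2$. Let $c_j=c_l=c'$. Up to errors of
the same size, we may insert the cut-off $\zeta(4r/(c't))$ and replace $\pa_t$ by
$-c'\pa_r$ in each factor. Let $H$ be a $Z$-derivative of the resulting
expression. By \eqref{A2},
$$
|H|_4\lesssim E^2T^{-2}\jb{q_j}^{-2b},\qquad\|D_jH\|_2\lesssim E^2T^{-1-b}.
$$
Put $H'=-c'\pa_rH$. Then $\pa_tH-H'$ in $H^1$ and $\pa_tH'-c'^2\Delta H$ in $L^2$ are
$O(E^2T^{-1-b})$. Apply \eqref{ibp} to $H$ and $H'$, and use \eqref{far} for the
boundary terms. This gives
$$
\|(\Lambda^2+c'^2\Delta)P_\rho\cD_TH\|_{Y_\rho}\lesssim E^2T^{-b}.
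$$
The symbol here is $m_i^2+(c_i^2-c'^2)|\xi|^2$. If $c'\le c_i$, or if $\rho$ is
small, its inverse times $\widetilde p_\rho$ satisfies \eqref{mult}, and we are
done. In the remaining case $c'>c_i$ and $\rho\sim1$, and the second bound in
Lemma \ref{L:src}(iii) gives $O(E^2T^{-1/2})$. This proves the claim.

\smallskip
Next we sum over $T$. Let $n\le k$ and $0\le\delta\le\eta/8$. Suppose that $G$ is
supported in $\Sigma$ and that, for $|\alpha|\le n$,
\begin{equation}\label{hyp}
\begin{aligned}
\|Z^\alpha G\|_{L^1L^1}&\lesssim\ve T^{1+\eta/2},\\
\|P_\rho\cD_TZ^\alpha(G-\cB_\rho)\|_{Y_\rho}
 &\lesssim\ve\rho^{\eta-\delta}T^{\delta-1/2}\qquad(T\gtrsim\rho^{-1/2}).
\end{aligned}
\end{equation}
Then
\begin{equation}\label{sum}
\|G\|_{X_n^{1/2-\delta}}\lesssim\ve.
\end{equation}
Indeed, by Lemma \ref{L:src}(i) the times $T\le\delta_1\rho^\eta S$ contribute
$O(\ve\rho^{\eta/2}S^{-1/2})$ to the sum over $T$. The later times satisfy
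$T\gtrsim\rho^{-1/2}$. By \eqref{hyp} and \eqref{low} they contribute
$O(\ve\rho^{\eta/2-\delta}S^{\delta-1/2}+\ve\varpi(\rho)S^{-1/2})$. Each of these
terms is $O(\ve\varpi(\rho)\rho^\delta S^{\delta-1/2})$, as required.

By \eqref{A2} and \eqref{C1}, $|F(w)|_{k^-}$ is $O(E^2t^{3-3b})$ in $L^1$. So
\eqref{sum} gives $\|F_i(w)\|_{X^{1/2}_{k^-}}\lesssim\ve$, and by \eqref{b2} the
norm of $\sup_x|w_i^0|_{k^-}$ in $L^2(I_T)$ is $O(\ve T^{-1/2})$. By \eqref{f},
\eqref{C2} and \eqref{time}, the function $\mu$ of Lemma \ref{L:loc} obeys the same
bound. Convolution with $\jb t^{-3/2}$ preserves it: Young's inequality handles
$s\ge T/2$, and the times $s\le T/2$ give $O(\ve T^{-1}\log(2+T))$. Hence
$\sup_{\Omega_2}|u_i|_{k^-}$ and $\|g_i\|_{k^-}$ obey this bound as well. By Lemma
\ref{L:src}(ii), $g_i$ is regular, and \eqref{sum} yields
\begin{equation}\label{S1}
\|G_i\|_{X^{1/2}_{k^-}}\lesssim\ve.
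\end{equation}

Now apply Lemma \ref{L:block} with $a=1/2$, and use \eqref{p1} in the elementary
inequality
\begin{equation}\label{landau}
|v(t)|+|\pa_tv(t)|\lesssim\int_{t-1}^t(|v|+|\pa_t^2v|)\,ds.
\end{equation}
We conclude that, for massive $i$,
\begin{gather}
\bigl\|\sup\nolimits_\Omega(|u_i|_{k^-}+|\pa u_i|_{k^-})\bigr\|_{(L^2\cap L^\infty)(I_T)}
\lesssim\ve T^{-1/2},\label{S2}\\
|u_i|_{k^-}+|\pa u_i|_{k^-}\lesssim\ve\jb r^{-1}t^{-1/2}\log(2+t).\label{S3}
\end{gather}

\subsection{Estimates along light rays}\label{ss:ray}
We prove that, for any fixed speed in the definition of $\cJ$,
\begin{equation}\label{ray}
\cJ_{T,Q}\bigl(\sup\nolimits_\omega|V|_{k^-}^2\bigr)\lesssim\ve^2T^{-1}\log^3(2+T/Q).
\end{equation}
Fix $\rho$ and put $L=2+\rho^{-1}+T/Q$. Let $\ve^2\varpi(\rho)^2T^{-1}x_R$ be the term
with index $R$ in $\cJ_{T,Q}(\sup_\omega|P_\rho V|^2_{k^-})$. Since
$\sum\varpi(\rho)|\log\rho|^{3/2}<\infty$, Minkowski's inequality reduces
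\eqref{ray} to
$$
\sum_Rx_R\lesssim\log^3L.
$$
By \eqref{S1} we are dealing with $(\rho,1/2)$-blocks $h$, and a bound
$r[h]\le AT^{-1/2}$ gives $x_R\lesssim A^2$. Thus \eqref{b1} settles the case
$T\le L^2$. Let $T\ge L^2$. Then $\tau\ge1$, $\rho T\ge T^{1/2}$ and $|q|\gtrsim T/L$.

There are $O(\log L)$ indices $R\ge\delta_1\rho T$. For these we use \eqref{vS}. The
function $d$ and the pieces $v_S$ with $S\ge\delta_1T$ together satisfy
$r[\,\cdot\,]\lesssim T^{-1/2}$. Each other $v_S$ satisfies the same bound, and its
data have size $O(S^{-1/2})$. Lemma \ref{L:free}(iii) therefore gives
$$
x_R^{1/2}\lesssim1+\sum_{1\le S\le T}\min\{1,L^5(S^{-1}+S/T)\}^{1/2}\lesssim\log L.
$$

Let $R\le\delta_1\rho T$. By \eqref{b0}, and \eqref{rad} applied after a cut-off to
$\cI$, we have $x_R\lesssim1$. To gain a power of $R$, apply Lemma \ref{L:shell} to
$v=P_\rho Z^\alpha w_j$ on the interval during which the line lies in
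$R\le r\le2R$. The first term on its right side is $O(\ve(\rho T)^{-1/2})$, by
\eqref{b0}. For $r\le t\min_lc_l/2$, the bounds \eqref{A2}, \eqref{C1} and
\eqref{S2} give
$$
|G_j|_{k^-}\lesssim\ve\bigl(\jb r^{-2}T^{-2a}+T^{-3b}+\jb r^{-3}T^{-1/2}\bigr).
$$
Applying $P_\rho$ multiplies this bound by at most $C\rho^{-3}$. The rest of $G_j$
lies at distance $\gtrsim T$ and contributes $O(\ve T^{-3})$. So the second term in
Lemma \ref{L:shell} is at most
$$
C\ve\rho^{-3}\bigl(R^{1/2}T^{-2a}+R^{5/2}T^{-3b}+T^{-1/2}\bigr)
\lesssim\ve\rho^{-3}T^{-1/2}R^{0.03}.
$$
The Sobolev inequality in $(r,\omega)$ and H\"older's inequality in $t$ now give
$x_R\lesssim\rho^{-7}R^{0.06-1/3}$. As
$\sum_R\min\{1,\rho^{-7}R^{-1/4}\}\lesssim\log L$, this proves \eqref{ray}.

\subsection{Pointwise estimates of the massless components}\label{ss:W}
Let $m_i=0$, and take $c=c_i$ in $\cJ$. On $\Sigma$ put
\begin{align*}
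\Xi&=(rt)^{-1/2}\sum_j\log(2+t/\jb{q_j}),\\
H_*&=r^{-2}t^{-a}\sum_j\jb{q_j}^{-b}+r^{-2}\sum_{c_j\ne c_i}\jb{q_j}^{-2b}+\Xi^3.
\end{align*}
Then $\Psi_j+r^{-1}\jb{q_j}^{-1/2}\lesssim\Xi\lesssim1$. For $R\le\delta_1T$, all
$\jb{q_j}$ are comparable to $T$. For $R\sim T$, each $q_j$ varies at a constant
nonzero rate along our lines, unless the line is outgoing and $c_j=c_i$, in which
case $\jb{q_j}\sim Q$. Integration gives
\begin{equation}\label{Hs}
\cJ_{T,Q}(H_*)\lesssim T^{-1}\log^3(2+T/Q)+T^{-2/5}Q^{-b}.
\end{equation}

Let $F_i^{\rm null}$ be the part of $F_i^{(2)}$ which involves only
$v=(w_j)_{m_j=0,\,c_j=c_i}$, and let $X=(-c_i,\omega)$. The differences
$\pa_sv-X_s\pa_rv$ and $\pa_l\pa_sv-X_lX_s\pa_r^2v$ are combinations of
$D_i\nabla^\beta v$, $|\beta|\le1$, and $r^{-1}Z^\beta v$, $|\beta|\le2$. The
coefficients have bounded $Z$-derivatives for $r\ge1$. The null condition thus
gives, as in \cite{KK},
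$$
|F_i^{\rm null}|_n\lesssim(|D_iv|_{n+1}+r^{-1}|v|_{n+2})|\pa v|_{n+1}
\lesssim E^2r^{-2}t^{-b}\jb{q_i}^{-b}.
$$

Fix $n=k^-$ for which all the preceding estimates hold, and let
$M=\sup|w'|_n/\Xi<\infty$. In a term of order three or more, at most one factor
carries more than $k/2$ fields. Such terms are therefore bounded by
$C(|V|_n+E\Xi)^2(|V|_n+E\Xi+|w'|_n)$. Using also \eqref{C1} and \eqref{cross}, we get
\begin{equation}\label{Fi}
|F_i(w)|_n\lesssim|V|_n^2+E^2(1+M)H_*.
\end{equation}
By \eqref{ray}, \eqref{Hs} and Lemma \ref{L:wave} with $p=1$, we have
$|w_i^0|_n\lesssim E^2(1+M)\Psi_i$. Also $|g_i|_n\lesssim Et^{-2a}$ by \eqref{g}, so
Kirchhoff's formula gives
$|\square_i^{-1}g_i|_n\lesssim Er^{-1}\jb{q_i}^{-2a}\lesssim E\Xi$. Hence
$M\lesssim E+E^2M$. It follows that $M\lesssim E$ and $|w_i^0|_n\lesssim\ve\Psi_i$.

By this bound, \eqref{A2} and \eqref{S2}, we now have $\mu\lesssim\ve/t$ in Lemma
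\ref{L:loc}. That lemma and \eqref{landau} give
$|u_i|_{k^-}+|\pa u_i|_{k^-}\lesssim\ve/t$ on $\Omega_2$. Consequently
$|g_i|_{k^-}\lesssim\ve/t$, and Lemma \ref{L:wave} with $p=1$ applies to the whole
source $G_i$. We conclude that, for massless $i$,
\begin{equation}\label{S4}
|u_i|_{k^-}+r|D_iw_i|_{k^-}\lesssim\ve\Psi_i,\qquad
|\pa u_i|_{k^-}\lesssim\ve\jb r^{-1}\jb{q_i}^{-1}.
\end{equation}

\subsection{Estimates of the energy}
Let $n=K/2+3$, so that $n\le k^-$ for large $k$. Put
$A(t)=\sup_\Omega(|U|'_n+(|u|'_n)^2)$. By \eqref{time}, \eqref{S2}, \eqref{S3} and
\eqref{S4},
\begin{equation}\label{coef}
\begin{gathered}
A\lesssim\ve,\qquad\int_s^tA\lesssim\ve(1+\log(t/s)),\\
\jb r(|u|'_n)^2\lesssim t^{-1}\log^2(2+t),\qquad\|(|u|'_n)^3\|_{L^2}\lesssim\ve.
\end{gathered}
\end{equation}
Since $F^{(2)}$ depends only on $(U,\nabla U)$, we have
$|\gamma|+|\pa\gamma|\lesssim A$. For $|\alpha|=p\le K$,
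\begin{multline}\label{comm}
\Bigl|\square_i\Gamma^\alpha u_i-\sum\gamma_{ij}^{ls}\pa_l\pa_s\Gamma^\alpha u_j\Bigr|\\
\lesssim A|U|'_{\max(p,1)}+(|u|'_n)^2\bigl(|u|+\jb r|U|'_{p-1}\bigr),
\end{multline}
where $|U|'_{-1}=0$. If $\Gamma^\alpha$ contains no rotation, then neither rotations
nor the factor $\jb r$ are needed in the norms of $U$ on the right.

Let $e=\sum_{|\alpha|\le K}\|\pa^\alpha U\|_{L^2}$. The functions $\pa_t^ju$ vanish on
$\pa\Omega$. Apply to them the elliptic estimate
$\|\nabla v\|_{H^{l+1}}\lesssim\|\Delta v\|_{H^l}+\|\nabla v\|_{L^2}$ repeatedly,
using \eqref{p1}. This gives
$$
e\lesssim\sum_{j\le K}\|\pa_t^jU\|_{L^2}+\sum_{|\alpha|<K}\|\pa^\alpha F(u)\|_{L^2}
\lesssim\sum_{j\le K}\|\pa_t^jU\|_{L^2}+\ve e+\ve.
$$
The energy inequality for $\pa_t^ju$, which is valid by \eqref{sym}, then yields
$e(t)\lesssim\ve+\int_1^t(Ae+\ve)\,ds$. By \eqref{coef} and Gronwall's inequality,
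$e\lesssim\ve t^{3/2}$.

Next let $e_p=\||U|'_p\|_{L^2}$, and apply the energy inequality to
$\zeta(r)\Gamma^\alpha u$. The commutators with $\zeta(r)$ and the part of $e_p$ over
$\Omega_2$ are $O(e)$. From \eqref{comm} we get
$$
e_p(t)\lesssim\ve t^{5/2}+\int_1^t\bigl(Ae_p+s^{-1}\log^2(2+s)\,e_{p-1}\bigr)\,ds.
$$
By induction $e_p\lesssim\ve t^{5/2}\log^{2p}(2+t)$. With the Sobolev inequality
$\|v\|_{L^\infty}\lesssim\|\nabla v\|_{H^1}$ for functions of bounded support, we obtain
\begin{equation}\label{top}
\bigl\||U|'_K\bigr\|_{L^2}+\sup\nolimits_\Omega(|u|_{K-3}+|\pa u|_{K-3})\lesssim\ve t^3.
\end{equation}

\subsection{Recovery of the lost derivatives}
Fix a small $\delta>0$, say $\delta=\eta/100$. The exponent in \eqref{top} does not
depend on $k$. Interpolation by \eqref{int} between the levels $k^-$ and $K-5$
reaches the level $k+6$ with $\theta=O(1/k)$. For large $k$, the estimates
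\eqref{S2}, \eqref{S3} and \eqref{S4} therefore hold at the level $k+6$ with an extra
factor $t^\delta$, into which we absorb the logarithms. So does the $L^2$ bound in
\eqref{C1}. This proves \eqref{A1} and \eqref{A2} with $C\ve$ in place of $E$, except
for the bound on $\|G_i\|_{X_k^a}$ and the bound on $|\pa u_i|_k$ in $r\ge2$.

Let $m_i>0$. By \eqref{Y} and \eqref{top},
$\|P_\rho\cD_TZ^\alpha(G_i-\cB_\rho)\|_{Y_\rho}\lesssim\ve T^4$ for $|\alpha|\le K-5$.
Interpolating with \eqref{reg} gives the second condition in \eqref{hyp} for $G_i$
with $n=k$. The first follows from the bounds just obtained. By \eqref{sum},
$\|G_i\|_{X^a_k}\lesssim\ve$.

Let $m_i=0$. Repeating the proof of \eqref{Fi} with the interpolated bounds, and
using \eqref{g}, we find
$$
|G_i|_{k+4}\lesssim\ve t^{3\delta}(H_*+r^{-2}t^{-1}).
$$
By \eqref{Hs} and $3\delta<1-b$, the value of $\cJ_{T,Q}$ on the right side is
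$O(\ve Q^{1/4-b}T^{-1/4})$. Lemma \ref{L:wave} with $p=b$ gives
$|\pa w_i|_k\lesssim\ve r^{-1}\jb{q_i}^{-b}$.

For small $\ve$ we have $C\ve\le E/2$. By continuity, \eqref{A1}, \eqref{A2} and
\eqref{top} hold as long as the solution exists, so it is global. The estimates
\eqref{d0}--\eqref{d3} follow from \eqref{S2}, \eqref{S3} and \eqref{S4}.\qed

\section{Proof of Theorem \ref{T2}}\label{s:blow}

\subsection{Quasimodes}
We first find $R_1$ with the following property. For every $n$ there are
arbitrarily large $\lambda$ and real functions $e\in H^2\cap H^1_0(\Omega)$,
vanishing for $r\ge R_1-1$, such that
\begin{equation}\label{qm}
\|e\|_{L^2}=1,\qquad\|(\Delta+\lambda^2)e\|_{L^2}\le\lambda^{-n}.
\end{equation}
The estimate for outgoing solutions that we use is of the type found in
\cite{Bu}.

Suppose that \eqref{res} fails for the radius $R-1$. Then for every $n$ there are
arbitrarily large $\lambda$, and $f$ supported in $r\le R-1$, such that
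$v=\cR(\lambda)f$ satisfies $\|v\|_{L^2(\Omega_R)}=1$ while
$\|f\|_{L^2}\le\lambda^{-n}$. For $r\ge R-1$ we have
$v=\sum_lh_l(\lambda r)Y_l(\omega)$, with spherical Hankel functions $h_l$ and
spherical harmonics $Y_l$. By \cite[\S10.49(iv)]{DLMF},
$$
y_l(r):=|\lambda rh_l(\lambda r)|^2
=\sum_{j=0}^l\frac{(2j)!\,(l+j)!}{4^j(j!)^2(l-j)!}(\lambda r)^{-2j}.
$$
Thus $y_l$ is non-increasing and tends to $1$, and the $j$th coefficient is at most
$(l+1/2)^{2j}$. If $l+1/2\le2\lambda R$, then $y_l(4R)\le4/3$. Otherwise Bessel's
equation gives
$$
y_l''\ge2\bigl(l(l+1)r^{-2}-\lambda^2\bigr)y_l\ge\lambda^2y_l\qquad(R\le r\le3R/2).
$$
As $y_l'\le0$, it follows that $y_l(R)\ge\cosh(\lambda R/2)\,y_l(3R/2)$.

The function $M(r)=r^2[v]^2$ is non-increasing, so $M(R)\le1$. Green's formula gives
$\lambda M(\infty)\le\|f\|_{L^2}$. Hence
$M(r)\lesssim\lambda^{-n}+e^{-\lambda R/2}$ for $r\ge4R$. Now cut $v$ off in
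$4R+1\le r\le4R+2$. By the interior elliptic estimate, the error in the equation is
$O(\lambda^{1-n/2})$ for large $\lambda$. Taking the real or imaginary part,
normalizing, and renaming $n$, we obtain \eqref{qm}.

\subsection{A bound for global solutions}
Let $\chi_0\in C_0^\infty(0,1)$ be non-negative and nonzero. Let
$\chi_1\in C_0^\infty(\overline\Omega)$ be non-negative and comparable on
$\Omega_{R_1}$ to the distance from $\pa\Omega$. Put $\chi=\chi_0(t-t_0)\chi_1(x)$
for $t_0\ge0$. Then $|\square\chi^4|\lesssim\chi$. Following the test function method
\cite{MP}, we find for any global solution of \eqref{bad} that
$$
\iint(u_2^4+u_3^4)\chi^4=\iint u_3\,\square\chi^4\le C\|\chi u_3\|_{L^4}.
$$
So $\|\chi u_2\|_{L^4}$ is bounded independently of $t_0$.

Let $\mathcal F$ be the Fr\'echet space of real smooth functions on $\R^3$ supported
in $\overline{\Omega_{R_1}}$. For $\varphi\in\mathcal F$ let $v_\varphi$ solve the
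Dirichlet problem $\square v_\varphi=0$ with data $(\varphi,0)$. Let $w_\varphi$ solve
$\square w_\varphi=v_\varphi^3$ with zero data and boundary values. A solution as in
Theorem \ref{T2} has $u_2=\ve^3w_\varphi$. It therefore suffices to find
$\varphi\in\mathcal F$ with
$$
p(\varphi):=\sup_{t_0\ge0}\|\chi w_\varphi\|_{L^4}=\infty.
$$
Suppose that there is none. The function $p$ is lower semicontinuous, so by
Baire's theorem it is bounded near some $\varphi_0$. Since
$6w_\varphi=\sum_{j=0}^3(-1)^{3-j}\binom3jw_{\varphi_0+j\varphi}$, it is bounded
near $0$. By homogeneity there is $s$ such that
\begin{equation}\label{ubp}
p(\varphi)\le C\|\varphi\|_{C^s}^3\qquad(\varphi\in\mathcal F).
\end{equation}

\subsection{Resonant growth}
Take $e$ as in \eqref{qm}, so that $\|e\|_{H^1}\lesssim\lambda$. Cut it off at
distance $\lambda^{-11}$ from $\pa\Omega$, and mollify at a small multiple of that
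scale. By Hardy's inequality we obtain $\varphi\in\mathcal F$ with
\begin{equation}\label{phi}
\|\varphi-e\|_{L^2}\lesssim\lambda^{-10},\qquad\|\varphi\|_{H^1}\lesssim\lambda,\qquad
\|\varphi\|_{C^s}\lesssim\lambda^{11(s+2)}.
\end{equation}
Let $\nu=(c^2\lambda^2+m^2)^{1/2}$ and $t\le\lambda^{n/2-5}$, with $n$ large. The
spectral theorem and conservation of energy give
\begin{equation}\label{stay}
\|v_\varphi-\cos(\nu t)e\|_{L^2}\lesssim\lambda^{-10},\qquad
\|v_\varphi\|_{L^6}\lesssim\lambda,\qquad\|w_\varphi\|_{L^2}\lesssim t^2\lambda^3.
\end{equation}
Put $y(t)=\int w_\varphi e\,dx$ and $\beta=\int e^4dx\gtrsim1$. By \eqref{qm} and
\eqref{stay}, $y''+\nu^2y=\beta\cos^3(\nu t)+O(\lambda^{-7})$. Hence
$$
y(t)=\frac{3\beta}{8\nu}\,t\sin(\nu t)+O(\beta\lambda^{-2}+t\lambda^{-8}).
$$
On the other hand, Hardy's inequality gives
$|y(t)|\lesssim\lambda\|\chi_1w_\varphi(t)\|_{L^4}$. With $t_0=\lambda^{n/2-6}$ we obtain
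$p(\varphi)\gtrsim\lambda^{n/2-8}$. For large $n$ and $\lambda$ this contradicts
\eqref{ubp} and \eqref{phi}.\qed

\subsection{Concluding remark}
For large $n$, \eqref{phi} and \eqref{stay} are incompatible with any polynomial rate
of local energy decay with a finite loss of derivatives. In particular, admissible
obstacles are weakly admissible. So the theorem of Katayama and Kubo is contained
in the case $m_1=\dots=m_N=0$ of Theorem \ref{T1}.

\section*{Appendix}

\noindent\emph{Proof of Lemma \ref{L:loc}.}
We may assume $R\ge3$. Put $R'=R+2$, and let $\cR^0$ be the free resolvent. Insert
$1=(1-\zeta^2)+\zeta^2$, with $\zeta=\zeta(r)$, into the resolvent identity. This
gives the identity of Vodev \cite{Vo}:
\begin{align*}
\cR(\lambda)-\cR(\lambda_0)={}&(\lambda^2-\lambda_0^2)\cR(\lambda)(1-\zeta^2)\cR(\lambda_0)\\
&+(\zeta+\cR(\lambda)[\Delta,\zeta])(\cR^0(\lambda)-\cR^0(\lambda_0))
(\zeta-[\Delta,\zeta]\cR(\lambda_0)).
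\end{align*}
After cutting off, it continues meromorphically. The kernel of $\pa_\lambda\cR^0$ is
$ie^{i\lambda|x-y|}/(4\pi)$. Hence, for real $\lambda_0$ and $|\lambda-\lambda_0|\le1$,
$$
\|\cR_{R'}(\lambda)-\cR_{R'}(\lambda_0)\|\lesssim|\lambda-\lambda_0|\jb{\lambda_0}^2
(1+\|\cR_{R'}(\lambda)\|)(1+\|\cR_{R'}(\lambda_0)\|).
$$
So \eqref{res} extends to $|\lambda-\lambda_0|\le\delta_1\jb{\lambda_0}^{-\ell-2}$. By
Cauchy's formula, the derivatives of $\cR_{R'}$ grow polynomially on $\R$.

Let $W(t)=\sin(t\sqrt{-\Delta})/\sqrt{-\Delta}$. Fix a large integer $J$, and let
$\varphi\in D(\Delta^J)$ be supported in $r\le R'$. On $\Omega_{R'}$, Stone's formula
reads
$$
W(t)\varphi=\frac1{2\pi i}\int_\R\sin(t\lambda)\jb\lambda^{-2J}
\bigl(\cR_{R'}(\lambda)-\cR_{R'}(-\lambda)\bigr)(1-\Delta)^J\varphi\,d\lambda.
$$
Three integrations by parts give
$\|W(t)\varphi\|_{L^2(\Omega_3)}\lesssim\jb t^{-3}\|\varphi\|_{H^{2J}}$.

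Rescale time so that $c=1$. Put $A=m^2-\Delta$, with the Dirichlet condition, and
$W_m(t)=\sin(t\sqrt A)/\sqrt A$. The one-dimensional Klein--Gordon kernel is
$\frac12\mathrm J_0(m\sqrt{t^2-s^2})$ for $|s|\le t$, where $\mathrm J_n$ is the Bessel
function. Taking its Fourier transform and integrating by parts, we get
$$
W_m(t)=W(t)-\int_0^t\frac{ms\,\mathrm J_1(m\sqrt{t^2-s^2})}{\sqrt{t^2-s^2}}\,W(s)\,ds.
$$
The kernel here is $O(s\jb{t^2-s^2}^{-3/4})$, so $W_m(t)\varphi$ decays like
$\jb t^{-3/2}$ in $L^2(\Omega_3)$. Let $L=J+\lceil n/2\rceil$. Applying this to
$A^j\varphi$ and using elliptic regularity, we obtain
\begin{equation*}\tag{A.1}
\|W_m(t)\varphi\|_{H^n(\Omega_2)}\lesssim\jb t^{-3/2}\|\varphi\|_{H^{2L}}
\end{equation*}
for $\varphi\in D(A^L)$ supported in $r\le R'$.

The source $f_2$ belongs to $D(A^L)$, but $f_1$ need not. Let $A_0$ be the Dirichlet
realization of $m^2-\Delta$ on $\Omega_{R'}$. Let $\chi$ be a cut-off, equal to $1$
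for $r\le R$ and to $0$ for $r\ge R+1$. Put
$$
z_0=\sum_{p<L}(-\pa_t^2)^pA_0^{-p-1}f_1.
$$
Then
$$
\square(z-\chi z_0)=f_2+\chi(-\pa_t^2)^LA_0^{-L}f_1+[\Delta,\chi]z_0.
$$
The right side belongs to $D(A^L)$. By elliptic regularity, its $H^{2L}$ norm and that
of $z_0$ are $O(\mu(t))$, with $\ell'=2J+1$. Duhamel's formula and (A.1) complete the
proof.\qed

\begin{thebibliography}{99}
\bibitem{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976).
\bibitem{Bu} N. Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. 180 (1998).
\bibitem{CSGS} S. N. Chandler-Wilde, E. A. Spence, A. Gibbs and V. P. Smyshlyaev, \emph{High-frequency bounds for the Helmholtz equation under parabolic trapping and applications in numerical analysis}, SIAM J. Math. Anal. 52 (2020).
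\bibitem{Ch} D. Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. 39 (1986).
\bibitem{De} Y. Deng, \emph{Multispeed Klein--Gordon systems in dimension three}, Int. Math. Res. Not. (2018); arXiv:1602.01820.
\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, Amer. Math. Soc., 2019.
\bibitem{Geo} V. Georgiev, \emph{Global solution of the system of wave and Klein--Gordon equations}, Math. Z. 203 (1990).
\bibitem{Ger} P. Germain, \emph{Global existence for coupled Klein--Gordon equations with different speeds}, Ann. Inst. Fourier 61 (2011).
\bibitem{GS} Z. Guo and J. Shen, \emph{Scattering for the quadratic Klein--Gordon equations}, arXiv:1906.01809.
\bibitem{Ik} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988).
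\bibitem{IP} A. D. Ionescu and B. Pausader, \emph{Global solutions of quasilinear systems of Klein--Gordon equations in 3D}, J. Eur. Math. Soc. 16 (2014).
\bibitem{Ka} S. Katayama, \emph{Global existence for coupled systems of nonlinear wave and Klein--Gordon equations in three space dimensions}, Math. Z. 270 (2012).
\bibitem{KK} S. Katayama and H. Kubo, \emph{An elementary proof of global existence for nonlinear wave equations in an exterior domain}, arXiv preprint, June 2007.
\bibitem{Kato} T. Kato, \emph{Abstract Differential Equations and Nonlinear Mixed Problems}, Lezioni Fermiane, Pisa, 1985.
\bibitem{KSS} M. Keel, H. F. Smith and C. D. Sogge, \emph{Global existence for a quasilinear wave equation outside of star-shaped domains}, J. Funct. Anal. 189 (2002).
\bibitem{Kl85} S. Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985).
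\bibitem{Kl86} S. Klainerman, \emph{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. 23 (1986).
\bibitem{MNS1} J. Metcalfe, M. Nakamura and C. D. Sogge, \emph{Global existence of solutions to multiple speed systems of quasilinear wave equations in exterior domains}, Forum Math. 17 (2005).
\bibitem{MNS2} J. Metcalfe, M. Nakamura and C. D. Sogge, \emph{Global existence of quasilinear, nonrelativistic wave equations satisfying the null condition}, Japan. J. Math. 31 (2005).
\bibitem{MS} J. Metcalfe and C. D. Sogge, \emph{Hyperbolic trapped rays and global existence of quasilinear wave equations}, Invent. Math. 159 (2005).
\bibitem{MP} E. Mitidieri and S. I. Pohozaev, \emph{A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities}, Proc. Steklov Inst. Math. 234 (2001).
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 10.
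\bibitem{Oh} M. Ohta, \emph{Counterexample to global existence for systems of nonlinear wave equations with different propagation speeds}, Funkcial. Ekvac. 46 (2003).
\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{ST} Y. Shibata and Y. Tsutsumi, \emph{On a global existence theorem of small amplitude solutions for nonlinear wave equations in an exterior domain}, Math. Z. 191 (1986).
\bibitem{St67} R. S. Strichartz, \emph{Multipliers on fractional Sobolev spaces}, J. Math. Mech. 16 (1967).
\bibitem{St77} R. S. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. 44 (1977).
\bibitem{Vo} G. Vodev, \emph{Semi-classical resolvent estimates and regions free of resonances}, Math. Nachr. 287 (2014).
\end{thebibliography}

\end{document}
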